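\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Rt}{\widetilde{R}}
\newcommand{\dt}{\widetilde{\partial}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\End}{End}
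\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{A power saving for unlikely intersections in arithmetic pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA$ be an abelian scheme of relative dimension $g$ over a ring of $S$-integers, or over any normal finitely generated domain of characteristic zero. Let $\cV\subset\cA$ be a Cohen--Macaulay subscheme of Krull dimension $d<g$ whose generic fibre is a variety lying in no proper coset. The arithmetic B\'ezout inequality bounds the isolated $N$-torsion points of $\cV$, counted with multiplicities and in all characteristics at once, by $O(N^{2d})$. We prove the bound $O(N^{2d-\delta})$. A power saving also holds for kernels of arbitrary homomorphisms of rank greater than $d$, for preimages under $[N]$ of smooth subschemes of codimension greater than $d$, and for tori. These are statements of Manin--Mumford and Zilber--Pink type over the integers in which no Galois invariance is assumed.
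\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
In characteristic zero, the distribution of torsion points on subvarieties is governed by the following theorem. It is due to Raynaud \cite{raynaud} when the base is a point, and to Gao and Habegger \cite{gh} in general.

\begin{thm}[Raynaud, Gao--Habegger]\label{mm}
Let $A$ be an abelian scheme of relative dimension $g$ over a smooth irreducible quasi-projective complex variety. Let $V\subset A$ be an irreducible subvariety such that $\bigcup_N [N]V$ is Zariski dense in $A$. If $\dim V<g$, then the torsion points are not Zariski dense in $V$.
\end{thm}

Over the integers the conclusion fails, since every closed point is torsion. There are two ways to recover a meaningful problem.
\begin{itemize}
\item \emph{Keep fewer points.} Following Richard \cite{richard}, Baldi, Richard and Ullmo \cite{bru} consider only reductions of entire Galois orbits of torsion points, and determine the Zariski closures of families of these.
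\item \emph{Keep all the points, and measure them.} One then expects an intersection which is unlikely for dimension reasons to be much smaller than B\'ezout's inequality allows.
\end{itemize}
This paper is about the second problem. Its prototype is the theorem of Bugeaud, Corvaja and Zannier \cite{bcz} that $\log\gcd(a^N-1,b^N-1)=o(N)$ for multiplicatively independent integers $a,b$. The left hand side measures the intersection of the $N$-torsion of $\Gm^2$ with a one-dimensional scheme, the closure of the point $(a,b)$. This was extended by Corvaja and Zannier \cite{cz05} and by Levin \cite{levin}. Silverman \cite{silverman} showed that the abelian analogue follows from Vojta's conjecture; see \cite{surfaces} for abelian surfaces, and \cite{oai} for an announced proof of Vojta's conjecture. All these results concern schemes of dimension one, and none of them saves a power of $N$.

In higher dimension, Campagna and Dill \cite{cd} conjecture an estimate of the same shape for the unlikely intersections of a subscheme of a torus with flat subgroup schemes. It is an integral counterpart of the Zilber--Pink conjecture. They prove it in dimension one, and obtain partial results in dimension two. As a first open case they ask whether
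\begin{equation}\label{aN}
a_N:=\#\,\Z[T]/\bigl(T^N-1,\ (T+1)^N-1,\ (T-1)^N-1\bigr)
\end{equation}
satisfies $\log a_N=o(N^2)$.

We prove estimates of this kind in every dimension $d\geq 2$, with a power saving, for subschemes that lie in no proper coset. They hold for tori and for abelian schemes, and the base may have any dimension.

\subsection{Main results}\label{mainresults}
Let $\Oo$ be a normal domain of characteristic zero, finitely generated over $\Z$, with fraction field $K$. The basic example is a ring of $S$-integers. Let $\cA$ and $\cA'$ be either two abelian schemes or two split tori over $\Oo$, of relative dimensions $g,g'\geq1$ and with generic fibres $A,A'$. We put $\nu=2$ in the abelian case and $\nu=1$ in the toric case.

For a scheme $Z$ of finite type over $\Z$, the local ring at an isolated point is finite. We define the \emph{weight} of $Z$ by
\[
w(Z):=\sum_{x\in Z\text{ isolated}}\log\#\Oo_{Z,x}.
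\]
For instance, the spectrum of a finite ring $B$ has weight $\log \# B$.

We call a locally closed subscheme $\cV\subset\cA$ \emph{transverse} if
\begin{itemize}
\item it is integral and Cohen--Macaulay, and dominates $\Spec\Oo$;
\item its generic fibre $V$ is geometrically integral, and is not contained in a translate of a proper algebraic subgroup of $A_{\overline K}$.
\end{itemize}
The Cohen--Macaulay condition holds for regular schemes, and on a dense open subset of any integral $\cV$. Throughout, $d=\dim\cV$ is the Krull dimension. Since $\dim V\geq 1$, we have $d\geq2$. In the statements below, $\delta>0$ depends only on $g$ and $g'$, and the implied constants do not depend on $N$ or $\varphi$.

Our first result is an integral version of Theorem \ref{mm}, with the same inequality between dimensions.

\begin{thm}\label{thmtorsion}
Let $\cA$ be an abelian scheme and let $\cV\subset\cA$ be transverse. If $d<g$, then for every $N\geq 1$
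\[
w(\cV\cap\cA[N])\ll N^{2d-\delta}.
\]
\end{thm}

B\'ezout's inequality gives $N^{2d}$; see Corollary \ref{trivial}. Over a ring of $S$-integers, a closed point of $\cV\cap\cA[N]$ is isolated exactly when it is not a reduction of an $N$-torsion point of $V$. So the theorem bounds the torsion on the vertical fibres of $\cV$ which does not come from characteristic zero. For curves it has the following consequence.

\begin{cor}
Let $\Oo$ be a ring of $S$-integers. Let $\mathcal C/\Oo$ be a smooth proper curve of genus at least $3$, embedded in its Jacobian by means of a section. Let $t_\pp(N)$ be the number of points of $\mathcal C(\overline{\kappa(\pp)})$ which are killed by $N$ and are not reductions of $N$-torsion points in $\mathcal C(\overline K)$. Then
\[
\sum_{\pp}t_\pp(N)\log\#\kappa(\pp)\ll N^{4-\delta}.
\]
\end{cor}

Theorem \ref{thmtorsion} is a special case of a statement of Zilber--Pink type. We fix a Euclidean norm on $H\otimes\mathbb R$ for each group of homomorphisms $H$ that occurs, such that non-zero elements of $H$ have norm at least $1$.

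\begin{thm}\label{thmkernel}
Let $\cV\subset\cA$ be transverse. For every $\varphi\in\Hom(\cA,\cA')$ with $\dim\varphi(A)>d$,
\[
w(\cV\cap\ker\varphi)\ll\norm{\varphi}^{\nu d-\delta}.
\]
\end{thm}

For tori over rings of integers, the conjecture of Campagna and Dill predicts $o(\norm\varphi^{d})$ here.

The zero section can be replaced by a subscheme with no group structure at all. The saving is then measured by
\[
\rho(\varphi):=\min\{\norm{\psi\circ\varphi}:\ \psi\in\End(A')\otimes\mathbb R,\ \norm\psi=1\}.
\]
This number is positive exactly when $\varphi$ is surjective. We have $\rho(\varphi)\ll\norm\varphi$, and $\rho([N])\asymp N$ when $\cA=\cA'$.

\begin{thm}\label{thmgeneral}
Let $\cV\subset\cA$ be transverse. Let $\cY\subset\cA'$ be an integral locally closed subscheme, smooth over $\Oo$ of relative dimension $e$. If $d+e<g'$, then for every non-zero $\varphi\in\Hom(\cA,\cA')$
\[
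w(\cV\cap\varphi^{-1}\cY)\ll\norm\varphi^{\nu d}\,(1+\rho(\varphi))^{-\delta}.
\]
\end{thm}

We have not optimised $\delta$, but for curves in tori the proof gives a simple value. It answers the question on \eqref{aN}.

\begin{thm}\label{thmexplicit}
Let $\cV\subset\Gm^g$ be transverse, with $d=2$ and $g\geq3$. Then for $N\geq 2$
\[
w(\cV\cap\mu_N^g)\ll N^{2-\frac{g-2}{3g-2}}\log N.
\]
In particular $\log a_N\ll N^{13/7}\log N$.
\end{thm}

\begin{rmk}
The strict inequality between dimensions is needed. For the line $y=x+1$ in $\Gm^2$ over $\Z$, the weight has order $N^2$ when $6\nmid N$; see \cite{cd}.

We do not treat subschemes contained in proper cosets. These include sections, for which the corresponding statement would be a power saving in the theorem of \cite{bcz}. Nor do we count vertical components of positive dimension, which cannot occur when $\varphi$ is an isogeny and $\Oo$ is a ring of $S$-integers. Both are allowed in the conjecture of \cite{cd}, so Theorem \ref{thmkernel} does not contain all of that conjecture.
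\end{rmk}

\subsection{Strategy of the proof and outline of the paper}
We use neither the Galois action on torsion points nor Diophantine approximation. The starting point is Stepanov's method \cite{stepanov}, as applied to subgroups of a finite field by Garc\'ia and Voloch \cite{gv} and by Heath-Brown and Konyagin \cite{hbk}, and the related Wronskian method of Corvaja and Zannier \cite{cz08,cz13}. These work on one curve in one characteristic. Here the auxiliary functions must serve all primes at once, and they must cut out points in a scheme of any dimension.

\subsubsection{Thickening}
Put $n=\norm\varphi^\nu$. The intersection $Z$ is defined by equations of degree and logarithmic height $O(n)$. We thicken $Z$ to order $r$ along a vector field on $\cV$, which multiplies its weight by about $r$. By translation invariance, the $r$-jet of $\varphi$ along this vector field, moved to the origin, is described by functions whose size is only logarithmic in $n$. Polynomials of degree $L$ on $\cA'$ separate such jets for $r\asymp L^{g'}$. Hence the thickening is defined by equations of size $O(Ln)$. In B\'ezout's inequality we lose $L^{d+e}$ and gain $L^{g'}$.

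\subsubsection{Denominators}
All this holds only after inverting a determinant $\Delta$, and $Z$ may meet the divisor of $\Delta$ with high multiplicity. In Section \ref{secprelim} we prove a B\'ezout inequality which allows such a denominator. Its cost is $n^{d-1}$ times a small factor.

Section \ref{seczero} proves the separation of jets, uniformly in $\varphi$. Section \ref{secthick} constructs the thickening, and Section \ref{secproofs} deduces the theorems.

\section{Preliminaries and an arithmetic B\'ezout inequality}\label{secprelim}
In Sections \ref{secprelim}--\ref{secthick}, $\cV$ and $\cY$ are as in Theorem \ref{thmgeneral}, but we do not assume $d+e<g'$. Put $D=d+e$. Implied constants depend only on $\Oo,\cA,\cA',\cV,\cY$, the norms, and auxiliary choices made independently of $\varphi$.

\subsection{Reduction to the affine case}
We identify $Z=\cV\cap\varphi^{-1}\cY$ with the closed subscheme $y=\varphi(v)$ of $\cV\times_\Oo\cY$. Taking finite affine covers, we may assume that $\cV=\Spec R_0$ and $\cY=\Spec R_1$. Let $F$ be the fraction field of $R_0$. It has transcendence degree $d-1$ over $\Q$. Put
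\[
R=R_0\otimes_\Oo R_1,
\]
and write $v\in\cA(R_0)$ and $y\in\cA'(R_1)$ for the tautological points.

The ring $R$ is smooth over $R_0$. So it is Cohen--Macaulay, its maximal ideals have height $D$, and non-zero elements of $R_0$ are not zero divisors in $R$.

\subsection{Elements of bounded size}
Fix surjections $\Z[X]\to R_0$ and $\Z[X']\to R_1$, where $X$ and $X'$ are finite sets of variables. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. Let $R(s,t)\subset R$ be the image of the set of polynomials in $\Z[X,X']$ of degree at most $s$ in $X$, degree at most $t$ in $X'$, and length at most $\exp(s)$. Define $R_0(s)\subset R_0$ in the same way, without the variables $X'$.

We have $R(s,t)R(s',t')\subset R(s+s',t+t')$. A sum of $q$ elements of $R(s,t)$ lies in $R(s+\log q,t)$.

\begin{lemma}\label{count}
Let $1\leq t\leq s$.
\begin{enumerate}
\item We have $\log\#R(s,t)\ll s^dt^e$.
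\item Let $0\neq\Delta\in R_0(\sigma)$ with $1\leq\sigma\leq s$. If the image of $R(s,t)$ in $R/\Delta R$ has $q$ elements, then $\log q\ll\sigma s^{d-1}t^e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_1$ be the fraction field of $R_1$. By flatness, $R\subset F\otimes_KF_1$. Choose transcendence bases $a=(a_1,\dots,a_{d-1})$ of $F/\Q$ and $b=(b_1,\dots,b_e)$ of $F_1/K$. A basis of $F_1$ over $K(b)$ embeds $R$ in a matrix ring over $F(b)$, with $R_0$ acting by scalars. A basis of $F$ over $\Q(a)$ then embeds $R$ in a matrix ring over $\Q(a,b)$, in such a way that the matrices attached to $R_0$ do not involve $b$.

Let $q_0\in\Z[a]$ and $q_1\in\Z[a,b]$ be common denominators for the matrices attached to $X$ and to $X'$. Multiplying by $q_0^{\lfloor s\rfloor}q_1^{\lfloor t\rfloor}$, we embed $R(s,t)$ in the set of matrices over $\Z[a,b]$ whose entries have degree $O(s)$ in $a$, degree $O(t)$ in $b$, and length $\exp(O(s))$. This proves (1).

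For (2), choose $q$ elements of $R(s,t)$ which are distinct modulo $\Delta$, and let $u\geq s$. As $f$ runs over the chosen elements and $h$ over $R(u,t)$, the sums $f+\Delta h$ are distinct and lie in $R(u+\sigma+1,t)$. Hence
\[
q\cdot\#R(u,t)\leq\#R(u+\sigma+1,t).
\]
Iterating $\lceil s/\sigma\rceil$ times gives $q^{s/\sigma}\leq\#R(5s,t)$. Now apply (1).
\end{proof}

\subsection{B\'ezout's inequality with a denominator}
Let $\Rt$ be the semilocal ring of $R$ at a non-empty finite set of maximal ideals. No constant below depends on this set. For an ideal $J\subset\Rt$ of finite index and $0\neq\Delta\in R_0$, put
\[
w(J):=\log\#(\Rt/J),\qquad
w_\Delta(J):=\lim_{\ell\to\infty}\frac{(D-1)!}{\ell^{D-1}}\,w(J^\ell+\Delta\Rt).
\]
The limit exists by Hilbert--Samuel theory. In a Cohen--Macaulay local ring, the multiplicity of an ideal of finite colength is at least its colength. (Pass to an infinite residue field and use \cite[Thms.~14.14 and 17.11]{matsumura}.) Applying this to the local rings of $\Rt$ and of $\Rt/\Delta\Rt$, we get
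\begin{equation}\label{CM}
w(J)\leq\lim_{\ell\to\infty}\frac{D!}{\ell^D}\,w(J^\ell),\qquad w(J+\Delta\Rt)\leq w_\Delta(J).
\end{equation}

\begin{prop}\label{bezout}
Let $J\subset\Rt$ have finite index, let $0\neq\Delta\in R_0$, and let $1\leq t\leq s$.
\begin{enumerate}
\item If $J$ is generated by elements of $R(s,t)$ and $\Delta\in R_0(\sigma)$ with $\sigma\geq1$, then
\[
w_\Delta(J)\ll\sigma s^{d-1}t^e.
\]
\item If $\Delta\in R_0(s)$ and $\Delta J\subset(f_1,\dots,f_q)\subset J$ for some $f_i\in R(s,t)$, then
\[
w(J)\ll s^dt^e+w_\Delta(J).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We begin with (2). Since $\Rt/J$ is finite, $R$ surjects onto it. Fix a finite set $\Sigma\subset R$ of representatives. Every $h\in\Rt$ then satisfies
\[
\Delta h=\Delta a+\sum_if_ih_i\qquad\text{for some }a\in\Sigma,\ h_i\in\Rt.
\]
We apply this repeatedly, collecting equal monomials in the $f_i$ at each step. We obtain
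\begin{equation}\label{digits}
\Delta^\ell h\equiv\sum_{|\alpha|<\ell}\Delta^{\ell-|\alpha|}a_\alpha f^\alpha\pmod{J^\ell},\qquad a_\alpha\in\Sigma.
\end{equation}
The sum has at most $\ell^q$ terms, and neither $q$ nor $\Sigma$ depends on $\ell$. So for large $\ell$ it lies in $R(2\ell s,2\ell t)$, for every $h$. By Lemma \ref{count}(1), the module $M=\Rt/J^\ell$ therefore satisfies $\log\#(\Delta^\ell M)\ll\ell^Ds^dt^e$. Also $\#(M/\Delta^\ell M)\leq\#(M/\Delta M)^\ell$. Hence
\[
w(J^\ell)\leq O(\ell^Ds^dt^e)+\ell\, w(J^\ell+\Delta\Rt),
\]
and (2) follows from \eqref{CM}.

For (1), use \eqref{digits} with $1$ in place of $\Delta$. It shows that $R(2\ell s,2\ell t)$ surjects onto $\Rt/J^\ell$ for large $\ell$. Lemma \ref{count}(2) then gives $w(J^\ell+\Delta\Rt)\ll\ell^{D-1}\sigma s^{d-1}t^e$ for large $\ell$.
\end{proof}

\subsection{Equations for the intersection}\label{coordinates}
Since $\Oo$ is normal, abelian schemes over $\Oo$ are projective, and homomorphisms between their generic fibres extend over $\Oo$ \cite[Ch.~I]{fc}. We fix an immersion $(x_0:\dots:x_m)\colon\cA'\to\mathbb P^m_\Oo$ sending the zero section to $(1:0:\dots:0)$, as follows.
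\begin{itemize}
\item In the abelian case, take a symmetric, rigidified, very ample line bundle $\cL$ whose ring of sections is generated in degree one. Choose generators $x_i$ of $H^0(\cA',\cL)$ with $x_0(0)=1$ and $x_i(0)=0$ for $i\geq1$.
\item In the toric case, with standard coordinates $T_i$, take $(1:T_1-1:\dots:T_{g'}-1)$, and let $\cL$ be the trivial bundle.
\end{itemize}
Put $z_i=x_i/x_0$ and $z=(z_1,\dots,z_m)$. On the chart $x_0\neq0$ the zero section is defined by $z=0$. An invariant vector field sends each $z_i$ to a polynomial in $z$ with coefficients in $\Oo$.

Let $B$ be a noetherian $\Oo$-algebra and $P\in\cA'(B)$. A \emph{coordinate system} for $P$ is a finite set of vectors $u\in B^{m+1}$, each obtained by applying a linear form $P^*\cL\to B$ to $(P^*x_0,\dots,P^*x_m)$, whose entries together generate the unit ideal. One always exists, because $P^*\cL$ is a projective module.

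\begin{lemma}\label{size}
Let $\varphi\neq0$ and $n=\norm\varphi^\nu$. Then $\varphi(v)$ has a coordinate system with entries in $R_0(O(n))$, and $y-\varphi(v)$ has one with entries in $R(O(n),O(1))$.
\end{lemma}

\begin{proof}
The toric case is clear. In the abelian case we use complete systems of addition laws, as in \cite{lr}. By the theorem of the cube, $x_i(P+P')\,x_j(P-P')$ is given by a form $B_{ij}$ over $\Oo$ of bidegree $(2,2)$ in $x(P),x(P')$. Let $u,u'$ run over coordinate systems for $P,P'$. The columns of the matrices $(B_{ij}(u,u'))$ form a coordinate system for $P+P'$, and their rows form one for $P-P'$. So systems in $R_0(s)$ and $R_0(s')$ give systems for $P\pm P'$ in $R_0(2s+2s'+O(1))$. Similarly, $[2]^*\cL\cong\cL^4$ gives a system for $2P$ in $R_0(4s+O(1))$.

Expand in base $2$ the coordinates of $\varphi$ in a fixed basis. Then $\varphi=\sum_{j\leq q}2^j\varphi_j$, where $2^q\ll\norm\varphi$ and the $\varphi_j$ lie in a fixed finite set. The point $2^j\varphi_j(v)$ has a system in $R_0(O(4^j))$. The $j$-th partial sum then has one in $R_0(s_j)$, with $s_j\leq2s_{j-1}+O(4^j)$. Hence $s_q\ll4^q\ll n$. One more subtraction gives the claim for $y-\varphi(v)$.
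\end{proof}

From now on we assume, as we may, that $Z$ has an isolated point. We let $\Rt$ be the semilocal ring of $R$ at the isolated points of $Z$, and $I\subset\Rt$ the ideal of $Z$. Then $I$ has finite index and $w(I)=w(Z)$.

Over $\Rt$, the point $y-\varphi(v)$ lies in the chart $x_0\neq0$. Let $\zeta=(\zeta_1,\dots,\zeta_m)\in\Rt^m$ be its coordinates, so that $I=(\zeta_1,\dots,\zeta_m)$. The vectors of a coordinate system have the form $u=u_0\cdot(1,\zeta)$, and the $u_0$ generate the unit ideal of $\Rt$. So for $f\in R_0[z]$ of degree at most $L$, with homogenisation $f^{\mathrm{hom}}$ of degree $L$,
\begin{equation}\label{homog}
\text{the ideal }f(\zeta)\Rt\text{ is generated by the elements }f^{\mathrm{hom}}(u)\in R.
\end{equation}
In particular $I$ is generated by elements of $R(O(n),O(1))$. Proposition \ref{bezout} now gives the following, on taking $\Delta=1$ for the first assertion. That assertion is a form of the arithmetic B\'ezout inequality; compare \cite{bgs,cd}.

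\begin{cor}\label{trivial}
We have $w(Z)\ll n^d$. If $0\neq\Delta\in R_0(\sigma)$ with $\sigma\geq1$, then $w_\Delta(I)\ll\sigma n^{d-1}$.
\end{cor}

\section{A zero estimate and separation of jets}\label{seczero}

\subsection{Choice of a vector field}
\begin{lemma}\label{derivation}
There is a non-zero $\Oo$-derivation $\partial$ of $R_0$ with the following property. Let $k\subset F$ be its field of constants. Then $F$ is the function field of a smooth projective geometrically integral curve $C$ over $k$. Moreover, the image of the rational map $\iota\colon C\dashrightarrow A_k$ given by $v$ lies in no translate of a proper algebraic subgroup of $A_{\kbar}$.
\end{lemma}

\begin{proof}
Since $\cV$ is transverse, the sum map $V^j\to A$ is dominant for large $j$. So a non-zero invariant $1$-form $\omega$ on $A$ has non-zero restriction to $V$.

Let $t_1,\dots,t_h$ be a transcendence basis of $F/K$, with dual derivations $\partial_1,\dots,\partial_h$. Choose a discrete valuation of $F$, trivial on $K$, for which $t_1$ has non-zero value. The elements $\langle\omega,\partial_i\rangle$ span a finite-dimensional $K$-vector space, so the non-zero ones have only finitely many valuations. For a large integer $q$, put
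\[
\partial=\partial_1+\sum_{i=2}^hq^i\,t_1^{q^i-1}\partial_i.
\]
The non-zero terms in the resulting expression for $\langle\omega,\partial\rangle$ have distinct valuations. Hence $\omega\mapsto\langle\omega,\partial\rangle$ is injective.

The derivation $\partial$ kills $t_i-t_1^{q^i}$ for $i\geq2$. So $F$ has transcendence degree one over $k$, and $k$ is algebraically closed in $F$ because the characteristic is zero. This gives $C$.

Connected algebraic subgroups of $A_{\kbar}$ are defined over $\overline K$. If $\iota(C)$ lay in a proper coset, some non-zero invariant form over $\overline K$ would therefore vanish on $\partial$. This is impossible, since $F\otimes_K\overline K$ is a field and injectivity is preserved by extension of scalars. Finally, multiply $\partial$ by a non-zero element of $R_0$ so that it preserves $R_0$.
\end{proof}

We fix $\partial$, and generators $E_l$ of the $\Oo$-module $\Lie(\cA')$ of invariant vector fields. Write
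\begin{equation}\label{lift}
\varphi_*\partial=\sum_la_lE_l,\qquad\dt=\partial+\sum_la_lE_l,
\end{equation}
with $a_l\in R_0$ chosen additively in $\varphi$. Each $a_l$ is a $\Z$-linear combination of finitely many fixed elements, with coefficients $O(\norm\varphi)$. The vector field $\dt$ on $\cV\times_\Oo\cA'$ is tangent to the graph of $\varphi$ and to its translates.

\subsection{The zero estimate}
\begin{prop}\label{zero}
There is $c\geq1$, depending only on $g$ and $g'$, with the following property. If a form of degree $L\geq1$ in $x_0,\dots,x_m$, with coefficients in $\kbar$, vanishes on $\varphi\iota(C)$ but not on $A'$, then
\[
\rho(\varphi)\ll L^c.
\]
In the toric case one can take $c=2g'$.
\end{prop}

We work over $\kbar$ throughout the proof.

\begin{proof}[Proof in the toric case]
We use the theorem of Brownawell and Masser \cite{bm}. Let $u_1+\dots+u_q=0$, where the $u_i$ are functions on $C$ with zeros and poles in a finite set $S$, and suppose that no non-empty proper subsum vanishes. Then each $u_i/u_j$ has degree at most
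\[
\binom{q-1}{2}\bigl(\#S+\max\{0,2\operatorname{genus}(C)-2\}\bigr).
\]
Our form is a linear combination of $O(L^{g'})$ characters of $A'$. Apply the theorem to a minimal subsum which vanishes on $\varphi\iota(C)$. We get a non-trivial character $\lambda$ of $A'$ such that $\lambda\varphi\iota$ has degree $O(L^{2g'})$.

By Lemma \ref{derivation}, the map $\chi\mapsto\operatorname{div}(\chi\iota)$ is injective on characters of $A$. Hence $\norm{\lambda\varphi}\ll L^{2g'}$. Take $\psi=(\lambda,1,\dots,1)$ in the definition of $\rho$.
\end{proof}

\begin{proof}[Proof in the abelian case]
We first find a $\dt$-invariant variety of small degree. We do so by differentiating equations, as is usual in zero estimates \cite{philippon}.

\emph{Step 1.} Fix an affine open $C^\circ\subset C$ on which $\partial$ is regular and nowhere zero, and on which the fixed elements occurring in \eqref{lift} are regular. Choose a chart $A'_j=\{x_j\neq0\}$ which meets $\varphi\iota(C)$. Embed $C^\circ\times A'_j$ in an affine space, using a fixed embedding of $C^\circ$ and the coordinates $x_i/x_j$. There $\dt$ is the restriction of a polynomial vector field of degree $O(1)$. It is tangent to the graph $G$ of $\varphi\iota$.

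Let $W\supset G$ be an irreducible component of the zero locus of our form in $C^\circ\times A'_j$. It has dimension $g'$ and degree $O(L)$. At a general point, the tangent space of an irreducible affine variety is cut out by the differentials of equations of degree at most the degree of the variety. This follows by taking general linear projections onto hypersurfaces.

So if $\dt$ is not tangent to $W$, there is a polynomial $f$ of degree at most $\deg W$ which vanishes on $W$, while $\dt f$ does not. But $\dt f$ vanishes on $G$. Replace $W$ by a component of $W\cap\{\dt f=0\}$ containing $G$. The dimension drops, and the new degree is $O((\deg W)^2)$. After fewer than $g'$ steps, we reach an irreducible $W\supset G$ to which $\dt$ is tangent, with
\[
\deg W\ll\Lambda:=L^{2^{g'}}.
\]

The automorphism $(p,a)\mapsto(p,a-\varphi\iota(p))$ of $C\times A'$ takes $\dt$ to $\partial$. An irreducible subvariety to which $\partial$ is tangent has positive-dimensional fibres over its image in $A'$, so it is a product. Therefore the closure of $W$ is
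\[
\overline W=\{(p,\varphi\iota(p)+a):\ p\in C,\ a\in U\}
\]
for an irreducible subvariety $U\subset A'$ of dimension $l<g'$. Looking at a general fibre over $C$, we see that $\deg U\leq\deg W$.

\emph{Step 2.} For $\chi\in\Hom(A,A')$, where the homomorphisms are defined over $K$, define
\[
\mu_\chi\colon C\times U\to A',\quad(p,a)\mapsto\chi\iota(p)+a,\qquad Q(\chi)=(\mu_\chi^*\cL)^{l+1}\in\Z_{\geq0}.
\]
This intersection number has the following properties.
\begin{enumerate}
\item[(a)] $Q$ is a quadratic form. Indeed, embed $\kbar$ in $\mathbb C$. The class $(\mu_\chi)_*[C\times U]$ is the Pontryagin product of $\chi_*\iota_*[C]$ and $[U]$, and the action of $\chi$ on $H_2=\bigwedge^2H_1$ is quadratic in $\chi$.
\item[(b)] $Q(\chi)\ll\Lambda\norm\chi^2$. Indeed $\mu_\chi^*\cL\otimes\mu_{-\chi}^*\cL\cong(\chi\iota)^*\cL^2\boxtimes\cL^2|_U$, and both factors on the left are nef. So $Q(\chi)\leq2^{l+1}(l+1)\deg((\chi\iota)^*\cL)\deg U$.
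\item[(c)] $Q(\varphi)\leq\deg W\ll\Lambda$. To see this, intersect $\overline W$ with $l+1$ general hyperplane sections pulled back from $A'$.
\item[(d)] If $Q(\chi)=0$, then $\chi(A)$ stabilises $U$. Indeed the image of $\mu_\chi$ then has dimension $l$, so $\chi\iota(p)+U$ does not depend on $p$. The differences of points of $\iota(C)$ generate $A$, by Lemma \ref{derivation}.
\end{enumerate}

\emph{Step 3.} Let $h\leq4gg'$ be the rank of $\Hom(A,A')$. In a fixed basis, $2Q$ has a positive semidefinite integer matrix, with entries $O(\Lambda)$ by (b). The product of its non-zero eigenvalues is a positive integer, so each of them is $\gg\Lambda^{1-h}$. By (c), we can therefore write
\[
\varphi=\varphi_0+\varphi_1\ \text{ in }\Hom(A,A')\otimes\mathbb R,\qquad\varphi_0\in\ker Q,\qquad\norm{\varphi_1}^2\ll\Lambda^h.
\]
The space $\ker Q$ is spanned by elements of $\Hom(A,A')$. The sum of their images is an abelian subvariety of $A'$ defined over $K$. By (d) it has dimension at most $l<g'$. By Poincar\'e's reducibility theorem it is killed by some non-zero $\psi\in\End(A')$. Then $\psi\varphi=\psi\varphi_1$, and so $\rho(\varphi)\ll\norm{\varphi_1}\ll\Lambda^{h/2}$.
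\end{proof}

\subsection{Separation of jets}
Let $v(\tau)\in A(F[[\tau]])$ be the image of $v$ under the Taylor homomorphism $f\mapsto\sum_j(\partial^jf)\tau^j/j!$. Consider the formal arc
\[
\xi(\tau)=\varphi(v(\tau))-\varphi(v)\in A'(F[[\tau]]).
\]
It passes through the origin, so its coordinates $z(\xi)$ are defined. We say that \emph{degree $L$ separates $r$-jets} for $\varphi$ if the map
\[
\{f\in F[z]:\deg f\leq L\}\longrightarrow F[\tau]/(\tau^r),\qquad f\longmapsto f(z(\xi)),
\]
is surjective.

\begin{cor}\label{separation}
Let $r\asymp L^{g'}$ be the dimension of the space of forms of degree $L$ on $A'$. If $\rho(\varphi)/L^c$ exceeds a suitable constant, then degree $L+1$ separates $r$-jets for $\varphi$.
\end{cor}

\begin{proof}
Let $s_1,\dots,s_r$ be a $K$-basis of that space, and choose $j$ with $x_j(\varphi(v))\neq0$. By Proposition \ref{zero}, the elements $(s_i/x_j^L)(\varphi(v))$ of $F$ are linearly independent over $k$. So their Wronskian with respect to $\partial$ is non-zero. This means that the restrictions of the $s_i/x_j^L$ to the arc $\varphi(v(\tau))$ form a basis of $F[\tau]/(\tau^r)$.

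Let $t$ be the translation of $A'_F$ by $\varphi(v)$. It takes $\xi(\tau)$ to $\varphi(v(\tau))$. In the toric case, $t^*$ preserves the polynomials of degree at most $L$, and we are done. In the abelian case, the bundle $\cL^{L+1}\otimes t^*\cL^{-L}$ is algebraically equivalent to $\cL$. Geometrically it is a translate of $\cL$, so it has a section $s$ which does not vanish at the origin. The products $s\cdot t^*s_i$ are forms of degree $L+1$ over $F$. Divided by $x_0^{L+1}$ and restricted to $\xi$, they form a basis of $F[\tau]/(\tau^r)$.
\end{proof}

\begin{rmk}\label{genericonly}
Proposition \ref{zero} and Corollary \ref{separation} involve only the generic fibre $A'$. They apply to any abelian variety, respectively split torus, over $K$ in its place.
\end{rmk}

\section{Thickening the intersection}\label{secthick}

\subsection{Statement of the main proposition}
\begin{prop}\label{key}
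Let $\varphi\neq0$ and $n=\norm\varphi^\nu$. Let $L,r\geq1$ be integers such that degree $L$ separates $r$-jets for $\varphi$. Put $\sigma=r^2\log(3rLn)$. Then
\[
w(\cV\cap\varphi^{-1}\cY)\ll\frac{(Ln+\sigma)^dL^e}{r}+r^{D-2}\,\sigma\,n^{d-1}.
\]
\end{prop}

\subsection{Proof of Proposition \ref{key}}
We use divided powers, so that no prime has to be inverted. Let $\Gamma\subset\Q[\tau]/(\tau^r)$ be the subring with $\Z$-basis $\tau_j=\tau^j/j!$, for $0\leq j<r$. The ideal $\Gamma_+$ spanned by the $\tau_j$ with $j\geq1$ satisfies $\Gamma_+^r=0$.

Extend $\partial$ to $R$ by $R_1$-linearity, and then to $\Rt$. By Leibniz's rule,
\[
\theta=\sum_{j<r}\tau_j\,\partial^j
\]
is an automorphism of the $\Gamma$-algebras $R_0\otimes_\Z\Gamma$ and $\Rt\otimes_\Z\Gamma$. Its inverse is obtained by replacing $\partial$ with $-\partial$. It fixes $\Oo$ and the point $y$.

Modulo $\tau^r$, the arc $\xi$ is the point $\varphi(\theta v)-\varphi(v)$ of $\cA'(R_0\otimes\Gamma)$. This point is zero modulo the nilpotent ideal generated by $\Gamma_+$, so it lies in the chart $x_0\neq0$. It defines a homomorphism of $R_0$-algebras
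\[
\eps\colon R_0[z]\longrightarrow R_0\otimes\Gamma,\qquad z_i\longmapsto z_i(\xi)\in R_0\otimes\Gamma_+.
\]

\subsubsection{The auxiliary polynomials}
\begin{lemma}\label{auxiliary}
There are a non-zero $\Delta\in R_0(O(\sigma))$ and an $R_0$-linear map $\lambda\colon R_0\otimes\Gamma\to R_0[z]$ with
\[
\lambda(1)=\Delta,\qquad\eps\circ\lambda=\Delta\cdot\mathrm{id},
\]
such that the polynomials
\[
f_{ij}:=z_i\,\lambda(\tau_j)-\lambda\bigl(\eps(z_i)\tau_j\bigr)\qquad(1\leq i\leq m,\ 0\leq j<r)
\]
have degree at most $L+1$ and coefficients in $R_0(O(\sigma))$. These polynomials lie in $\ker\eps$.
\end{lemma}

\begin{proof}
The arc $\xi(\tau)$ differs from $\varphi(v(\tau))$ by a translation independent of $\tau$. So $(v(\tau),\xi(\tau))$ is an integral curve of $\dt$. For a monomial $f$ in $z$, the coefficient of $\tau_j$ in $\eps(f)$ is therefore $(\dt^jf)|_{z=0}$.

By \eqref{lift}, $\dt$ lifts to a derivation of $\Z[X,z]$ whose coefficients have degree $O(1)$ and length $O(\norm\varphi)$. Applied to a polynomial of degree $q$, it raises the degree by $O(1)$ and multiplies the length by $O(q\norm\varphi)$. Hence, if $\deg f\leq L$, all coefficients of $\eps(f)$ lie in
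\[
R_0\bigl(O(r\log(3rLn))\bigr).
\]

By hypothesis, there are $r$ monomials of degree at most $L$ whose images form a basis of $F\otimes\Gamma=F[\tau]/(\tau^r)$. Let $\Delta$ be the determinant of these images in the basis $(\tau_j)$. This determinant and its cofactors lie in $R_0(O(\sigma))$. For $j\geq 1$, Cramer's rule gives a linear combination $\lambda(\tau_j)$ of the chosen monomials, with cofactors as coefficients, such that $\eps(\lambda(\tau_j))=\Delta\tau_j$. Put $\lambda(1)=\Delta$.

The bounds on $f_{ij}$ follow, since the structure constants of $\Gamma$ are at most $2^r$. Finally, $\eps(f_{ij})=\eps(z_i)\Delta\tau_j-\Delta\eps(z_i)\tau_j=0$.
\end{proof}

\subsubsection{The thickened ideal}
View $\Rt$ as an $R_0[z]$-algebra through $z\mapsto\zeta$, and $R_0\otimes\Gamma$ as one through $\eps$. Define
\[
M:=\Rt\otimes_{R_0[z]}(R_0\otimes\Gamma)=(\Rt\otimes\Gamma)\big/\bigl(\zeta_i-\eps(z_i)\bigr)_{1\leq i\leq m},
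\qquad J:=\ker(\Rt\to M).
\]

\begin{lemma}\label{thick}
The ideal $J$ has the following properties.
\begin{enumerate}
\item $I^r\subset J$. In particular $J$ has finite index.
\item $w(J)\geq r\,w(I)-r\,w(I+\Delta\Rt)$.
\item The ideal $J'$ generated by the $f_{ij}(\zeta)$ satisfies $\Delta J\subset J'\subset J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In $M$ we have $\zeta_i=\eps(z_i)\in\Gamma_+M$, and $\Gamma_+^r=0$.

(2) The equations $\zeta_i=\eps(z_i)$ define the closed subscheme of $\Spec(\Rt\otimes\Gamma)$ on which
\[
y-\varphi(v)=\varphi(\theta v)-\varphi(v),
\]
that is, on which $y=\varphi(\theta v)$. The ideal of this subscheme is $\theta(I\otimes\Gamma)$. So $\theta$ induces a ring isomorphism $(\Rt/I)\otimes\Gamma\cong M$, and
\[
\log\#M=r\,w(I).
\]

As an $\Rt$-module, $M$ is generated by the $\tau_j$. The element $\Delta\tau_j=\eps(\lambda(\tau_j))$ is the image of $\lambda(\tau_j)(\zeta)\in\Rt$. Hence the image of $\Rt$ in $M$ contains $\Delta M$, and
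\[
w(J)\geq\log\#M-\log\#(M/\Delta M).
\]
Filter $M/\Delta M$ by the submodules generated by $\tau_j,\dots,\tau_{r-1}$. Each of the $r$ graded pieces is a cyclic $\Rt$-module killed by $\Delta$. It is also killed by the $\zeta_i$, because $\eps(z_i)\in R_0\otimes\Gamma_+$. So $\log\#(M/\Delta M)\leq r\,w(I+\Delta\Rt)$.

(3) We have $J'\subset J$ because $\eps(f_{ij})=0$. By the definition of the $f_{ij}$, the map
\[
R_0\otimes\Gamma\longrightarrow R_0[z]/(f_{ij})_{i,j}
\]
induced by $\lambda$ commutes with each $z_i$. It is therefore $R_0[z]$-linear. Tensoring with $\Rt$ gives an $\Rt$-linear map $M\to\Rt/J'$ which sends $1$ to $\Delta$. Since $J$ kills $1\in M$, we get $\Delta J\subset J'$.
\end{proof}

\subsubsection{End of the proof}
By \eqref{homog} and Lemmas \ref{size} and \ref{auxiliary}, the ideal $J'$ is generated by elements of $R(O(Ln+\sigma),O(L))$. So Proposition \ref{bezout}(2) and Lemma \ref{thick}(3) give
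\[
w(J)\ll(Ln+\sigma)^dL^e+w_\Delta(J).
\]
By Lemma \ref{thick}(1) we have $w_\Delta(J)\leq w_\Delta(I^r)=r^{D-1}w_\Delta(I)$. By Lemma \ref{thick}(2) and \eqref{CM} we have $r\,w(I)\leq w(J)+r\,w_\Delta(I)$. Since $D\geq2$, these combine to give
\[
r\,w(I)\ll(Ln+\sigma)^dL^e+r^{D-1}w_\Delta(I).
\]
Finally $w_\Delta(I)\ll\sigma n^{d-1}$ by Corollary \ref{trivial}. Dividing by $r$ proves Proposition \ref{key}.\qed

\section{The power saving, Theorems \ref{thmtorsion} and \ref{thmkernel}--\ref{thmexplicit}}\label{secproofs}
We keep the notation $n=\norm\varphi^\nu$.

\subsection{Proof of Theorem \ref{thmgeneral}}\label{proofgeneral}
By Corollary \ref{trivial}, we may assume that $\rho=\rho(\varphi)$ is large. Put
\[
\eta=\frac1{2c+2g'^2},\qquad L=\lfloor\rho^\eta\rfloor.
\]
Then $L^c\leq\rho^{1/2}$. By Corollary \ref{separation}, degree $L+1$ separates $r$-jets for some $r\asymp L^{g'}$. Since $D\leq g'-1$ and $\rho\ll n$, we have
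\[
L\,r^D\ll L^{g'^2}\ll n^{1/2}.
\]
In Proposition \ref{key} we therefore have $\sigma\ll r^2\log(3n)\ll n$, and
\[
w(Z)\ll n^dL^{D-g'}+r^Dn^{d-1}\log(3n)\ll\frac{n^d}{L}\ll n^d\rho^{-\eta}.
\]
This proves the theorem.\qed

\subsection{Proof of Theorems \ref{thmkernel} and \ref{thmtorsion}}
Here $\cY$ is the zero section, so that $e=0$ and $R=R_0$. By Corollary \ref{trivial}, we may assume that $\norm\varphi$ is large.

\subsubsection{Choice of a quotient}
Fix an isogeny from $A'$ to a product of $K$-simple abelian varieties, respectively of copies of $\Gm$. Choose a maximal set of factors such that $\varphi(A)$ surjects onto their product $A''$. Let $\pi\colon A'\to A''$ be the resulting homomorphism.

The kernel of $\pi$ on $\varphi(A)$ is finite. Otherwise its neutral component would surject onto a further factor, contradicting maximality. So $\pi\varphi$ is surjective, and
\[
g'':=\dim A''=\dim\varphi(A)>d.
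\]
There are only finitely many possibilities for $\pi$, so we may regard it as fixed. We distinguish two cases.

\subsubsection{The case $\rho(\pi\varphi)\geq\norm\varphi^{1/2}$}
We apply Corollary \ref{separation} to $\pi\varphi$, as Remark \ref{genericonly} allows. Let $z''$ be the coordinates on $A''$. Take $L=\lfloor\rho(\pi\varphi)^\eta\rfloor$, with $\eta$ attached to $A''$ as in Section \ref{proofgeneral}. Then the polynomials of degree at most $L+1$ in $z''$, evaluated on the arc $\pi(\xi)$, surject onto $F[\tau]/(\tau^r)$ for some $r\asymp L^{g''}$.

Near the origin we can write $z''_i\circ\pi=p_i(z)/p_0(z)$, with fixed polynomials $p_i\in K[z]$ and $p_0(0)\neq0$. Multiplying by the unit $p_0(z(\xi))^{L+1}$, we see that degree $O(L)$ separates $r$-jets for $\varphi$ itself. The computation of Section \ref{proofgeneral}, with $g''$ in place of $g'$, gives
\[
w(Z)\ll n^d/L\ll n^d\norm\varphi^{-\eta/2}.
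\]

\subsubsection{The case $\rho(\pi\varphi)<\norm\varphi^{1/2}$}
We show that $Z$ lies on a divisor of small size. Let $h\leq4g'^2$ be the rank of $\End(A'')$. The linear map $\psi\mapsto\psi\pi\varphi$ on $\End(A'')\otimes\mathbb R$ is injective. Its least singular value is $\rho(\pi\varphi)$, and the others are $O(\norm\varphi)$. So the image of $\End(A'')$ is a lattice of rank $h$ and covolume $O(\norm\varphi^{h-1/2})$. By Minkowski's theorem, it contains a non-zero element of norm $O(\norm\varphi^{1-1/(2h)})$.

Compose this element with a fixed homomorphism $A''\to A'$ with finite kernel. We obtain
\[
0\neq\chi\in\End(\cA')\circ\varphi,\qquad\norm\chi\ll\norm\varphi^{1-1/(2h)}.
\]
Since $\cV$ is transverse, $\chi(v)\neq0$. So some vector $u$ in the coordinate system for $\chi(v)$ given by Lemma \ref{size} has a non-zero entry $\Delta=u_i$ with $i\geq1$. We have $\Delta\in R_0(O(\norm\chi^\nu))$. Also $\Delta\in I$, because $\chi$ vanishes on $\ker\varphi$. By \eqref{CM} and Corollary \ref{trivial},
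\[
w(Z)=w(I+\Delta\Rt)\leq w_\Delta(I)\ll\norm\chi^\nu n^{d-1}\ll n^{d-1/(2h)}.
\]
This proves Theorem \ref{thmkernel}. Theorem \ref{thmtorsion} is the case $\cA'=\cA$ and $\varphi=[N]$.\qed

\subsection{Proof of Theorem \ref{thmexplicit}}
Here $\cA'=\cA=\Gm^g$, $\varphi=[N]$, $D=d=2$ and $n\asymp\rho(\varphi)\asymp N$. Take $L=\lfloor N^{1/(3g-2)}\rfloor$. Since $g\geq3$, we have $L^{2g}\leq N^{6/7}$. So for large $N$, Corollary \ref{separation} applies with $c=2g$ and $r\asymp L^g$. Then $\sigma\ll L^{2g}\log N\ll N$, and Proposition \ref{key} gives
\[
w(\cV\cap\mu_N^g)\ll N^2L^{2-g}+L^{2g}N\log N\ll N^{2-\frac{g-2}{3g-2}}\log N.
\]

For the last assertion, embed $\cV=\Spec\Z[T,(T^3-T)^{-1}]$ in $\Gm^3$ by $(T,T+1,T-1)$. It is regular, and the three functions are multiplicatively independent modulo constants, so $\cV$ is transverse. The ring in \eqref{aN} is the coordinate ring of $\cV\cap\mu_N^3$. It is finite, because no complex number satisfies $|T|=|T+1|=|T-1|=1$. Hence $\log a_N=w(\cV\cap\mu_N^3)\ll N^{13/7}\log N$.\qed

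\end{document}
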